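\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\proof}{\noindent{\it Proof. }}
\newcommand{\proofend}{\hfill$\Box$\par\medskip}
\newcommand{\rem}{\noindent{\it Remark. }}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\TT}{\mathbb T}
\newcommand{\DD}{\mathbb Z^c}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\du}{\mathcal D}
\newcommand{\et}{{\rm et}}
\newcommand{\id}{{\rm id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\HOM}{\mathcal Hom}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Cell}{\operatorname{Cell}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

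\title{Duality via relative cycle complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Geisser proved that Bloch's complex of zero-cycles gives a duality for torsion \'etale sheaves on schemes over a perfect field. We extend this theorem to every quasi-compact and quasi-separated base, by using cycles which meet the faces properly in each fiber and working locally for the h-topology of the base. Nothing is assumed about the dimension, singularities or residue fields of the base, or about the order of the torsion. In this setting the cycle complex also satisfies biduality for all constructible sheaves, including $p$-torsion sheaves in characteristic $p$ and in mixed characteristic. The proofs rest on a moving lemma with finite coefficients over valuation rings.
\end{abstract}

\section{Introduction}

For a separated map $f:X\to Y$ of finite presentation, the functor $Rf_!$ on torsion \'etale sheaves has a right adjoint $Rf^!$. Poincar\'e duality computes it when $f$ is smooth and the torsion is invertible. Geisser \cite{G} showed that algebraic cycles do so without these two assumptions: if $X$ and $Y$ are of finite type over a perfect field, $\DD_X(n)$ is Bloch's complex of cycles of dimension $n\le0$, and $\F$ is a torsion sheaf, then
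\begin{equation}\label{old}
R\Hom_X(\F,\DD_X(n))\cong R\Hom_Y(Rf_!\F,\DD_Y(n)).
\end{equation}
He proved an analog over Dedekind rings of characteristic $0$ with perfect residue fields. The theory has two limitations. One is the base, as \eqref{old} fails already over imperfect fields. The other is that in characteristic $p$, biduality fails for $\Z/p$ even on the projective line \cite[\S6.3]{G}. We remove both by letting the cycles vary in families.

Let $S$ be any quasi-compact and quasi-separated scheme, and let $X$ be separated and of finite presentation over $S$. We use the site $X/S$ of pairs $(T,U)$, where $T$ is a scheme over $S$ and $U$ is \'etale over $X\times_ST$, with the h-topology in $T$ and the \'etale topology in $U$. The complex $\DD_{X/S}(n)$ is generated locally by subschemes of $U\times\Delta^i$ which are flat of relative dimension $n+i$ over $T$ and meet the faces properly in every fiber. Our main result (Theorem \ref{main}) is a quasi-isomorphism
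\begin{equation}\label{new}
R\Hom_{X/S}(\F,\DD_{X/S}(n))\cong R\Hom_{Y/S}(Rf_!\F,\DD_{Y/S}(n))
\end{equation}
for every map $f:X\to Y$ over $S$, every torsion \'etale sheaf $\F$ on $X$, and every $n\le0$. For $Y=S$ and $n=0$, the right hand side is $R\Hom_S(Rf_!\F,\Z)$, computed on the small \'etale site. The range of $n$ is optimal. If $S$ is the spectrum of a perfect field, then \eqref{new} is \eqref{old}. Over a Dedekind ring our complex differs from Geisser's, which contains vertical cycles and has $\mathbb G_m[1]$ in place of $\Z$ on the base. Other coefficients on the base are covered by Corollary \ref{shriek}, which expresses $Rf^!\G$ in terms of cycles for every constructible complex $\G$ on $S$.

Our second result (Theorem \ref{bidual}) is that the complex of zero-cycles $\DD_{X/S}$ is dualizing in the strong sense. For every constructible torsion sheaf $\F$ on $X$,
\begin{equation}\label{bi}
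\F\cong R\HOM_{X/S}(R\HOM_{X/S}(\F,\DD_{X/S}),\DD_{X/S}).
\end{equation}
To our knowledge, the $p$-primary part is new even over an algebraically closed field of characteristic $p$.

For invertible torsion, Gabber constructed dualizing complexes on excellent schemes with a dimension function and proved biduality on the small \'etale site \cite[XVII]{ILO}. For general torsion, Jannsen-Saito-Sato \cite{JSS} described dualizing complexes over perfect fields and one-dimensional bases. Comparisons of Bloch's complex with other dualizing complexes are due to Zhong \cite{Zh} and Ren \cite{Ren}; see Baudin-R\"ulling \cite{BR} for related work on Cartier crystals. The closest earlier results to \eqref{bi} are Kato's duality in characteristic $p$ on the relatively perfect site \cite{Ka}, its version with modulus by Krishna-Majumder \cite{KM}, and the duality of Kato-Suzuki \cite{KS} for $p$-adic nearby cycles of smooth schemes over a discrete valuation ring. Our site is not Kato's, but is modeled on Milne's site of pairs \cite{Mi}. Relative cycles as h-sheaves, and their relation to \'etale cohomology over a field, are due to Suslin and Voevodsky \cite{Su,SV1,SV2}.

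The proofs go as follows. The points of the h-topology are valuation rings $V$ with algebraically closed fraction field $K$. The key step (Theorem \ref{move}) is that, modulo any integer $m$, a higher Chow cycle on $X_K$ can be moved so that its closure meets the faces properly in every fiber over $V$. This reduces \eqref{new} to Geisser's theorem over $K$, which we use as an input. From Bloch's and Levine's proofs of localization \cite{B2,L} we take the idea of subdividing a cube at a general point and then into monomial pieces. We find the pieces from a torus orbit in a Hilbert scheme, as in Tevelev's tropical compactifications \cite{Te}. The new difficulty is that they are no longer cubes, but schemes such as $x_0\cdots x_k=\pi$. We fill these with multivalued simplices modulo $m$ by extracting roots of $\pi$. For \eqref{bi}, we show that the dual of the cycle complex sees only its term of degree zero, which is generated by the diagonal.

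Throughout, $S$ is quasi-compact and quasi-separated, and schemes over a base are separated and of finite presentation. We fix $m\ge1$ and put $\Lambda=\Z/m$. A set of negative dimension is empty. We use the limit arguments of EGA IV and the basic theorems of SGA 4 without comment.

\section{The dualizing complex}

Let $z_n(X,*)$ be Bloch's complex \cite{B1} of a scheme over a field, and $\DD_X(n)=z_n(-,*)[2n]$. We need the following results.

\begin{theorem}\label{known}
Let $X$ be a scheme over an algebraically closed field, and $n\le0$.

a) For $Z\subset X$ closed, $z_n(Z,*)\to z_n(X,*)\to z_n(X-Z,*)$ is a distinguished triangle.

b) We have $\DD_X(n)(X)\cong R\Gamma(X_\et,\DD_X(n))$. Modulo $m$, this complex has no cohomology in degrees less than $-2\dim X$.

c) For proper $f:X\to Y$, push-forward of cycles induces a quasi-isomorphism $\DD_X(n)/m\cong Rf^!\DD_Y(n)/m$.
\end{theorem}

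Part a) is \cite{B2,L}. Parts b) and c) are \cite[Thm.~3.1, Cor.~4.7]{G}, and the bound follows from duality and \cite[Prop.~2.2]{G}. The Beilinson-Lichtenbaum conjecture assumed there is now a theorem \cite{Vo}.

\subsection{Sites}

A {\it test ring} is a valuation ring $V$ with algebraically closed fraction field, always denoted by $K$. A finite family $\{T_a\to T\}$ of schemes over $S$ is an {\it h-covering} if every map $\Spec V\to T$ from a test ring lifts to some $T_a$. This defines the site $S_h$; for noetherian $S$ it is Voevodsky's \cite{GK}. A {\it neighborhood} of $V$ is a factorization $\Spec V\to T\to S$ through a scheme over $S$. The {\it stalk} of a presheaf at $V$ is the colimit of its values on the neighborhoods. Stalks are exact and commute with sheafification. They detect isomorphisms of sheaves by the following standard fact.

\begin{lemma}\label{compact}
If every map from a test ring to $T$ lifts to a member of a family $\{T_a\to T\}$, then a finite subfamily is an h-covering.
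\end{lemma}

\proof
We can assume that $T$ and the $T_a$ are affine. Suppose that for each finite set $J$ of indices, some test ring $V_J$ over $T$ lifts to no $T_a$ with $a\in J$. Take an ultrafilter containing all the sets $\{J\mid a\in J\}$. The ultraproduct of the $V_J$ is a test ring, so it lifts to some $T_a$. By finite presentation almost all $V_J$ lift to $T_a$, a contradiction.
\proofend

For $X$ over $S$, the objects of the site $X/S$ are the pairs $(T,U)$ with $T$ a scheme over $S$ and $U$ an \'etale scheme over $X_T$. A morphism $(T',U')\to(T,U)$ is an $S$-map $T'\to T$ with a compatible $X$-map $U'\to U$. The topology is generated by the families $\{(T,U_a)\}$ for finite families $\{U_a\to U\}$ which are \'etale coverings, and $\{(T_a,U_{T_a})\}$ for h-coverings $\{T_a\to T\}$. The localization of $X/S$ at $(T,U)$ is $U/T$.

Presheaves of complexes are understood up to coherent homotopy. If such a presheaf is uniformly bounded below in cohomology and satisfies \v Cech descent for the generating coverings, then it computes the hypercohomology of its sheafification. \'Etale cohomology with torsion coefficients satisfies h-descent \cite[\S5]{BM}. Hence $D^+(S_\et,\Lambda)\to D(S_h,\Lambda)$ is fully faithful, and the pull-back to $X/S$ of a torsion sheaf $\F$ on $X_\et$ has cohomology $R\Gamma(U_\et,\F)$ over $(T,U)$. We omit these pull-backs from the notation.

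\subsection{Families of cycles}

Fix an integer $n$. The faces of the cube $\square^N=\A^N$ are obtained by setting coordinates equal to $0$ or $1$. Let $Y$ be a scheme over $T$, and $A$ a simplex or a cube. A subset $Z\subset Y\times A$ with closed fibers over $T$ is {\it admissible} if
$$\dim\,(Z\cap(Y\times F))_t\le n+\dim F$$
for all $t\in T$ and all faces $F$ of $A$, including $A$ itself.

A {\it family} $\zeta$ assigns to each geometric point $t$ of $T$ a cycle $\zeta_t\in z_n(Y_t,i)$, compatibly with field extensions. An admissible closed subscheme $W\subset Y\times\Delta^i$ which is flat and finitely presented over $T$ defines a family $[W]$, whose value at $t$ is the $(n+i)$-cycle of $W_t$. Let $z_n(Y/T,i)$ be the group of families which are, h-locally on $T$, integral linear combinations of such $[W]$. Then $T'\mapsto z_n(Y_{T'}/T',i)$ is an h-sheaf of torsion free groups.

\begin{proposition}\label{stalk}
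a) The stalk of this sheaf at $V$ is the subgroup $z_n(Y_V/V,i)$ of $z_n(Y_K,i)$ generated by the subvarieties whose closure in $Y_V\times\Delta^i$ is admissible.

b) The face maps $d_j$, \'etale pull-back and proper push-forward, applied fiber by fiber, preserve the groups $z_n(Y/T,i)$.
\end{proposition}

\proof
Let $\zeta$ be a linear combination of families of the form $[W]$, $d_j[W]$ and $f_*[W]$ with $f$ proper. We claim that if $\zeta$ vanishes at $\Spec K$, then it vanishes on a neighborhood of $V$. We can assume that $T$ is affine and, by descending the data, noetherian. Passing to a closed subscheme, we can assume that $T$ is integral and that $\Spec K$ maps to its generic point. The cycles $\zeta_t$ are defined over the residue fields of $T$, and the generic one is zero. Any other local ring of $T$ is dominated by a discrete valuation ring of the function field. Specialization along this ring takes the generic cycle of a flat $W$ to its special cycle. It commutes with proper push-forward and, for admissible cycles, with intersection with the divisor defining $d_j$ \cite[Thm.~2.4, \S20.3]{Fu}. This proves the claim.

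By the claim, the stalk injects into $z_n(Y_K,i)$, and its image clearly lies in the stated subgroup. Conversely, the closure of a subvariety is flat and of finite type over $V$, hence finitely presented \cite[I Cor.~3.4.7]{RG}. If it is admissible, it therefore spreads out to a flat admissible subscheme over a neighborhood. This proves a).

Part b) is clear for pull-back. The subgroups in a) are stable under $d_j$ and $f_*$. Hence $d_j[W]$ and $f_*[W]$ agree at $K$ with linear combinations of flat families, and by the claim they do so on a neighborhood of $V$. We conclude by Lemma \ref{compact}.
\proofend

We define $\DD_{X/S}(n)$ to be the complex of sheaves on $X/S$ associated to
$$(T,U)\mapsto z_n(U/T,*)[2n],$$
and we write $\DD_{X/S}$ if $n=0$.

\section{A moving lemma}

\begin{theorem}\label{move}
Let $X$ be a scheme over a test ring $V$. For all $n\in\Z$ and $m\ge1$, the inclusion
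$$z_n(X/V,*)/m\to z_n(X_K,*)/m$$
is a quasi-isomorphism.
\end{theorem}

This is false integrally: for $X=\Spec V$ and $n=-1$, the image in $H_1=K^\times$ is $V^\times$. In this section we work over $V$, with valuation $v$ and value group $\Gamma$. Note that $\Gamma$ is a $\Q$-vector space.

\subsection{Subdivision}

A {\it correspondence} from an affine space $A$ to an affine space $B$ is a $\Lambda$-linear combination of integral closed subschemes $W\subset A\times B$ which are finite and surjective over $A$. It is determined by its generic fiber, a finite correspondence over $K$ \cite[Lecture 1]{MVW}. We form products and compositions on the generic fiber. The results are again correspondences, because the closure of the support of $W'\circ W$ lies in the image of $W\times_BW'$, which is finite over $A$.

For $M\subset B$ closed, let $C_p(M)$ be the group of correspondences from $\Delta^p$ to $B$ supported in $\Delta^p\times M$. The complex $C_*(M)$ is augmented by the degree. A correspondence from $B\times\A^1$ to $B'$ which takes $M\times\A^1$ into $M'$ induces a chain homotopy of maps $C_*(M)\to C_*(M')$, by the usual triangulation of $\Delta^p\times\Delta^1$.

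For $\pi=(\pi_1,\dots,\pi_r)\in V^r$, where some $\pi_j$ may be zero, put
$$D^k_\pi=\{(x_{jl})\in\A^{r(k+1)}\mid x_{j0}\cdots x_{jk}=\pi_j\text{ for }1\le j\le r\}.$$
Let $\delta_l:D^{k-1}_\pi\to D^k_\pi$ insert the coordinates $x_{jl}=1$ for all $j$.

\begin{lemma}\label{theta}
For every $\pi$ and $N$ there are chains $\theta_k\in C_k(D^k_\pi)$, $0\le k\le N$, such that $\theta_0$ has degree $1$ and $\partial\theta_k=\sum_l(-1)^l\delta_l\theta_{k-1}$.
\end{lemma}

\proof
Choose $b\in V^r$ with $b_j^m=\pi_j$, and let $\varphi:D^k_b\to D^k_\pi$ raise all coordinates to the $m$th power. We claim that $\varphi$ is zero on the reduced homology of $C_*$.

First let $r=1$ and $k\ge1$. The polynomial
$$h=(1-\tau)(y-x_0^m)(y-1)^{m-1}+\tau(y-x_0)^m$$
is monic in $y$ with constant term $(-1)^mx_0^m$. Thus $h=0$ defines a finite flat cover of $\A^{k+1}\times\A^1$, on which $yg=x_0^m$ for a polynomial $g$. Map this cover to $\A^{k+1}$ by
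$$(y,\;gx_1^m,\;x_2^m,\dots,x_k^m).$$
The resulting correspondence takes $D^k_b\times\A^1$ into $D^k_\pi$. At $\tau=1$ it is divisible by $m$. At $\tau=0$ it is $\varphi+(m-1)\varphi'$, where
$$\varphi'=(1,(x_0x_1)^m,x_2^m,\dots,x_k^m).$$
Hence $\varphi$ and $\varphi'$ induce homotopic maps. Repeating this with the coordinates $(x_0x_1,x_2,\dots,x_k)$, and so on, we reach the map $(1,\dots,1,(x_0\cdots x_k)^m)$, which is constant on $D^k_b$. For general $r$ we treat one factor at a time. This proves the claim.

We now use induction on $N$, the case $N=0$ being trivial. Take chains $\theta'_0,\dots,\theta'_{N-1}$ for $b$, and put $\theta_k=\varphi\theta'_k$ for $k<N$. The chain $\sum_l(-1)^l\delta_l\theta'_{N-1}$ is a reduced cycle, so its image under $\varphi$ is a boundary $\partial\theta_N$. Since $\varphi$ commutes with the $\delta_l$, we are done.
\proofend

The next lemma is a well-known consequence of Perron's algorithm.

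\begin{lemma}\label{cone}
A finite set of non-negative elements of a totally ordered $\Q$-vector space is contained in $\N g_1+\dots+\N g_r$ for some linearly independent $g_j>0$.
\end{lemma}

\proof
Choose $g_1,\dots,g_r>0$, with $r$ minimal, whose $\Q_{\ge0}$-span contains the set. If they are dependent, then after rescaling there is a relation $\sum_Ig_i=\sum_Jg_j$ with $I,J$ disjoint and non-empty. Choose the system and the relation with $|I|+|J|$ minimal, and let $i\in I$, $j\in J$. As $r$ is minimal, we can assume $g_i<g_j$. Replacing $g_j$ by $g_j-g_i$ enlarges the span and shortens the relation, a contradiction. Finally, divide the $g_j$ by a common denominator.
\proofend

Let $\M$ be a finite set of monomials $bt^u$ on $\square^N$, with $0\ne b\in V$ and $u\in\N^N$. A {\it chart} for $\M$ is a map $\psi:E\to\square^N$ with the following properties: $E$ is an integral closed subscheme of an affine space, $E_K$ is smooth and non-empty, the functions $\psi^*t_i$ are non-zero, and the functions $\psi^*\mu$, $\mu\in\M$, are totally ordered by divisibility. We write $\Cell(\square^N)$ and $\Cell(\Delta^N)$ for the cellular chain complexes of the real cube and simplex with coefficients in $\Lambda$.

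\begin{proposition}\label{subdiv}
There is a map of augmented complexes
$$s_0:\Cell(\square^N)\to C_*(\square^N)$$
such that $s_0(Q)\in C_*(Q)$ for every face $Q$, and such that $s_0(\square^N)$ is a sum of chains $\psi\theta$, with $\psi:E\to\square^N$ a chart for $\M$ and $\theta\in C_N(E)$.
\end{proposition}

\proof
Order $\Gamma'=\Q\infty\oplus\Gamma$ lexicographically, so that $\infty>\Gamma$. For $\mu=bt^u$, let $\ell_\mu(\gamma)=v(b)+\langle u,\gamma\rangle$. On the box $[0,\infty]^N\subset(\Gamma')^N$, consider the finite set $\mathcal L$ of affine functions
$$\gamma_i,\qquad\infty-\gamma_i,\qquad\ell_\mu-\ell_{\mu'}.$$
A {\it cell} is a non-empty subset of the box defined by prescribing a sign $+$, $0$ or $-$ for each of them. By Fourier-Motzkin elimination, the set of sign patterns which occur depends only on the signs of finitely many rational linear combinations of $\infty$ and the $v(b)$. By Lemma \ref{cone}, there is a linear map $\Gamma'\to\mathbb R$ which preserves these signs and sends $\infty$ to $1$. Hence the cells correspond to those of a subdivision of the real cube by hyperplanes. Let $\mathcal B$ be its barycentric subdivision, whose vertices are the cells $w$. Choose a point $\gamma(w)\in(\Gamma')^N$ in each cell. If $(w_0,\dots,w_k)$ is a simplex of $\mathcal B$, then each function in $\mathcal L$ is non-negative at all $\gamma(w_l)$, or non-positive at all of them.

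Apply Lemma \ref{cone} to $\infty$, the $v(b)$, and the elements $|\ell(\gamma(w))|$ for $\ell\in\mathcal L$. Write $a^{(j)}$ for the coefficient of $g_j$ in $a$. If $g_j\in\Gamma$, choose $\pi_j\in V$ of value $g_j$; otherwise put $\pi_j=0$. Since all coefficients are non-negative, $v(b)$ involves only those $g_j$ which lie in $\Gamma$, whereas $\infty$ involves at least one which does not.

Let $E^k\supset D^k_\pi$ be defined by the equations $x_{j0}\cdots x_{jk}=\pi_j$ for those $j$ with $\pi_j\ne0$. Its coordinate ring is free over $V$, and its generic fiber is the product of a torus and an affine space. In particular it is integral. For a simplex $\sigma=(w_0,\dots,w_k)$, define $\psi_\sigma:E^k\to\square^N$ by
$$t_i=\prod_{j,l}x_{jl}^{\gamma(w_l)_i^{(j)}}.$$
Up to a unit of $V$ we have
$$\psi_\sigma^*\mu=\prod_{j,l}x_{jl}^{\ell_\mu(\gamma(w_l))^{(j)}}.$$
If $\ell_\mu-\ell_{\mu'}$ is non-negative at all $\gamma(w_l)$, then these values have non-negative coefficients, so $\psi_\sigma^*\mu'$ divides $\psi_\sigma^*\mu$. Thus $\psi_\sigma$ is a chart.

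We have $\psi_\sigma\delta_l=\psi_{d_l\sigma}$, so by Lemma \ref{theta} the rule $\sigma\mapsto\psi_\sigma\theta_k$ is a map of augmented complexes. If $\sigma$ lies in the facet $\gamma_i=0$, then $t_i=1$. If it lies in the facet $\gamma_i=\infty$, then $t_i=\prod_j\pi_j^{\infty^{(j)}}=0$ on $D^k_\pi$. We identify these two facets with the faces $t_i=1$ and $t_i=0$, and obtain $s_0$ by composing with the subdivision operator.
\proofend

\subsection{General position}

Let $P$ be an affine space or a split torus of dimension $r$. A property holds for {\it general} $b\in P(V)$ if it holds whenever the reduction of $b$ lies in some dense open subset of the closed fiber. Such $b$ exist, because the residue field is infinite.

\begin{lemma}\label{general}
Let $B$ be of finite type over $V$, and let $Y\subset B\times P$ be the union of a closed subset and a closed subset of the generic fiber. If the fibers of $Y$ over $V$ have dimension at most $a+r$, then for general $b$, the fibers of $Y_b\subset B$ over $V$ have dimension at most $a$.
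\end{lemma}

\proof
We treat the two parts of $Y$ separately. The locus $Y'\subset Y$ where the fibers over $P$ have dimension greater than $a$ is closed, by Chevalley's semicontinuity theorem. Its image contains no generic point of a fiber of $P\to\Spec V$. Let $\xi$ be the generic point of the closed fiber. Every generization of $\xi$ is a generic point of a fiber, because $\mathcal O_{P,\xi}$ is the Gauss valuation ring. Since $Y'\to P$ is quasi-compact, its image misses an open neighborhood of $\xi$. This neighborhood contains the general section.
\proofend

The torus $\TT=\mathbb G_m^N$ acts on $\square^N$. For $Z\subset X\times\square^N$ and $\psi:E\to\square^N$, let
$$Z^\psi=\{(x,c,e)\in X\times\TT\times E\mid(x,c\,\psi(e))\in Z\}.$$

\begin{lemma}\label{flat}
Let $Z$ be admissible.

a) The fibers of $Z^\psi\to E$ have dimension at most $n+N$.

b) If $Z$ is a closed subset of $X_K\times\square^N$ of pure dimension $n+N$, then there is a finite set $\M$ of monomials such that for every chart $\psi$ for $\M$, the same bound holds for the closure of $Z^\psi$ in $X\times\TT\times E$.
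\end{lemma}

\proof
a) The orbit of $\psi(e)$ is open in a face $F$, and the orbit map has fibers of dimension $N-\dim F$. This gives the bound $(n+\dim F)+(N-\dim F)$.

b) Taking the union of the sets $\M$ for a finite affine cover, we can assume that $X$ is affine. Embed $X\times\TT$ into a projective space $\mathbb P$ on which $\TT$ acts diagonally. The closure of $Z\cap(X\times\TT)$ in $\mathbb P_K$ is a $K$-point $h$ of a Hilbert scheme $H$ of subschemes of dimension at most $n+N$. The torus acts diagonally on the Pl\"ucker coordinates of $H$. After clearing denominators, the non-zero coordinates of $t\mapsto t^{-1}h$ are therefore monomials. Let $\M$ be the set of these.

For a chart $\psi$, one of the $\psi^*\mu$ divides the others, so $e\mapsto\psi(e)^{-1}h$ extends to a morphism $E\to H$. The pull-back of the universal family is a closed subset of $\mathbb P\times E$ with fibers of dimension at most $n+N$. It contains the generic fiber of $Z^\psi\to E$, and it remains to see that this fiber is dense in $Z^\psi$. The set $Z^\psi$ is cut out by $N$ equations in $Z\times\TT\times E_K$, so its components have dimension at least $n+N+\dim E_K$. By a), they all dominate $E_K$.
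\proofend

\subsection{Proof of the moving lemma}

The two complexes of Theorem \ref{move} come from simplicial $\Lambda$-modules, and the first is generated by part of a basis of the second. By normalization, a homology class of degree $N$ of the quotient is represented by an element $z\in z_n(X_K,N)/m$ with all faces $d_iz$ in $z_n(X/V,N-1)/m$. We have to show that $z$ is a boundary modulo $z_n(X/V,N)/m$. Let $Z\subset X\times\Delta^N$ be the union of the support $|z|$ and the closures of the supports $|d_iz|$, placed in the corresponding faces. It is admissible, and $Z_K=|z|$.

\medskip\noindent{\it Step 1: Pull-back along good chains.}
For a generator $W$ of $C_p(M)$ and $Y\subset X\times M$, let $W^{-1}Y$ be the image of $Y\times_MW$ in $X\times\Delta^p$. For a face $F$ of $\Delta^N$, call a generator $W$ of $C_p(F)$ {\it good} if $W^{-1}Z$ is admissible. The good generators span a subcomplex $C^Z_*(F)$.

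For good $W$, take the refined intersection of $z$ and $W_K$ over the smooth variety $\Delta^N_K$, and push it forward to $W^{-1}|z|$. By the dimension bound this is a well-defined cycle $W^*z\in z_n(X_K,p)/m$. Associativity of refined products of correspondences \cite[\S8.1, \S16.1]{Fu} gives
$$d_j(W^*z)=(d_jW)^*z,$$
and $W^*z=W^*(d_iz)$ if $W$ lies in the $i$th face. These identities hold in the Chow groups of the supports, hence as cycles, again by the dimension bound. The second one shows that
\begin{equation}\label{faces}
\xi^*z\in z_n(X/V,*)/m\qquad\text{for }\xi\in C^Z_*(F),\ F\ne\Delta^N,
\end{equation}
because $W^{-1}\overline{|d_iz|}$ is closed and admissible.

\medskip\noindent{\it Step 2: The reduced homology of $C^Z_*(F)$ vanishes.}
Given a reduced cycle of degree $p$, apply the homotopy $h_b(y,\tau)=(1-\tau)y+\tau b$ for general $b\in F(V)$. The constant simplices at $b$ are good by Lemma \ref{general}, and they span a complex without reduced homology. So it suffices to show that the chain homotopy consists of good chains.

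Its terms are $h_b\circ(W\times\id)\circ(\eta,\tau)$, where $W$ is good, $\eta:\Delta^{p+1}\to\Delta^p$ is a degeneracy, and $\tau$ is an affine function on $\Delta^{p+1}$. For a face $\sigma$ of $\Delta^{p+1}$, the scheme $W_\sigma=\sigma\times_{\Delta^p}W$ is finite over $\sigma$ and has a projection $y$ to $F$. Consider
$$Y=\{(x,w,b)\in X\times W_\sigma\times F\mid(x,h_b(y(w),\tau(w)))\in Z\}.$$
Where $\tau\ne0$, we can use $h_b$ as a coordinate in place of $b$, which embeds $Y$ into $(Z\cap(X\times F))\times W_\sigma$. Where $\tau=0$, the set $Y$ is quasi-finite over $(\eta|_\sigma)^{-1}(W^{-1}Z)\times F$, and $\eta$ maps $\sigma$ linearly onto a face. In both cases the fibers over $V$ have dimension at most $n+\dim\sigma+\dim F$. Lemma \ref{general} gives the claim.

\medskip\noindent{\it Step 3: A subdivided simplex.}
Define $\kappa:\square^N\to\Delta^N$ by
$$\kappa(y)=(1-y_1,\;y_1(1-y_2),\;\dots,\;y_1\cdots y_{N-1}(1-y_N),\;y_1\cdots y_N).$$
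It takes a face $Q$ into a smallest face $\kappa Q$, which is proper if $Q$ is. On the real cube it is a cellular map of degree $\pm1$. Let $Q^\circ$ be the complement in $Q$ of its proper faces. On $Q^\circ$, the point $\kappa(y)$ determines the coordinates $y_i$ which precede the first vanishing one, and exactly $\dim\kappa Q$ of these are non-constant. Hence the fibers of $Q^\circ\to\kappa Q$ have dimension at most $\dim Q-\dim\kappa Q$, and $\kappa^{-1}Z$ is admissible.

For $\varepsilon\in\{0,1\}^N$, let $\rho_\varepsilon$ replace $y_i$ by $1-y_i$ whenever $\varepsilon_i=1$. Then $Z_\varepsilon=(\kappa\rho_\varepsilon)^{-1}Z$ is admissible. Its generic fiber is cut out by $N$ equations in $|z|\times\square^N$, so it has pure dimension $n+N$. Choose one set $\M$ as in Lemma \ref{flat}b) for all the $Z_{\varepsilon,K}$, and choose $s_0$ as in Proposition \ref{subdiv}. For $c\in V^N$, define $\lambda_\varepsilon:\square^N\to\square^N$ by
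$$\lambda_\varepsilon(t)=\rho_\varepsilon(\rho_\varepsilon(c)\,t),\qquad\text{that is,}\qquad\lambda_\varepsilon(t)_i=\varepsilon_i+(c_i-\varepsilon_i)t_i.$$

Cut the real cube into $2^N$ cubes. The cells are the images $Q_\varepsilon$ of the faces $Q$ under the same formula with all $c_i=\frac12$. A cell determines $Q$, and it determines $\varepsilon_i$ unless $t_i=1$ on $Q$, in which case $\lambda_\varepsilon|_Q$ does not depend on $\varepsilon_i$. Hence $Q_\varepsilon\mapsto\kappa\lambda_\varepsilon s_0(Q)$ is a well-defined chain map. Composing with subdivision, we get a map of augmented complexes
$$s:\Cell(\square^N)\to C_*(\Delta^N)$$
with $s(Q)\in C_*(\kappa Q)$. We claim that for general $c$,
\begin{equation}\label{small}
s(Q)\in C^Z_*(\kappa Q)\quad\text{for all }Q,\qquad s(\square^N)^*z\in z_n(X/V,N)/m.
\end{equation}

Let $Y\subset X\times\TT\times E$ be a subset of the kind considered in Lemma \ref{general}, with fibers of dimension at most $n+N$ over $E$, and let $W$ be a generator of $C_p(E)$. Over a face $\sigma$ of $\Delta^p$, the fibers of $Y\times_EW$ over $V$ have dimension at most $n+N+\dim\sigma$. By Lemma \ref{general}, the set $W^{-1}(Y_{\rho_\varepsilon(c)})$ is admissible for general $c$.

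Apply this to $Y=Z_\varepsilon^{\id}$ and the components $W$ of the $s_0(Q)$, using Lemma \ref{flat}a). This gives the first statement of \eqref{small}. For the second, write $s_0(\square^N)$ as a sum of chains $\psi\theta$. Apply the same argument to the closure $Y$ of $Z_{\varepsilon,K}^\psi$ and the components $W$ of $\theta$, using Lemma \ref{flat}b). We get finitely many closed admissible subsets of $X\times\Delta^N$ whose union contains the support of $s(\square^N)^*z$.

\medskip\noindent{\it Step 4: Conclusion.}
The inclusion of each face $F$ is good, because $Z$ is admissible. This defines a chain map $\Cell(\Delta^N)\to C^Z_*(\Delta^N)$. Let $s'$ be its composition with the cellular map induced by $\kappa$. Both $s$ and $s'$ preserve the augmentation and take $Q$ into $C^Z_*(\kappa Q)$. By Step 2 and the acyclic carrier theorem, they are homotopic by a homotopy $H$ with $H(Q)\in C^Z_*(\kappa Q)$. Since $s'(\square^N)=\pm\id$, Step 1 gives
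$$\pm z=s(\square^N)^*z+H(\partial\square^N)^*z+\partial\bigl(H(\square^N)^*z\bigr).$$
The first two terms lie in $z_n(X/V,N)/m$ by \eqref{small} and \eqref{faces}.
\proofend

\section{The main theorem}

Let $n\le0$. For a scheme $U$ over $T$, let $\cZ(U/T)$ be the complex of h-sheaves on $T$ associated to $T'\mapsto z_n(U_{T'}/T',*)[2n]/m$.

\begin{proposition}\label{descent}
a) The stalk of $\cZ(U/T)$ at $V$ is $R\Gamma((U_K)_\et,\DD(n)/m)$. A closed embedding $Z\to U$ of schemes over $T$ gives a distinguished triangle
$$\cZ(Z/T)\to\cZ(U/T)\to\cZ((U-Z)/T).$$

b) For every object $(T,U)$ of $X/S$,
$$R\Gamma((T,U),\DD_{X/S}(n)/m)\cong R\Gamma(T_h,\cZ(U/T)).$$

c) If $n=0$ and $U$ is \'etale over $T$, then the fundamental cycle induces $R\Gamma(U_\et,\Lambda)\cong R\Gamma(T_h,\cZ(U/T))$.
\end{proposition}

\proof
a) Combine Proposition \ref{stalk} with Theorems \ref{move} and \ref{known}.

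b) The right hand side is a presheaf on $X/S$ which is locally quasi-isomorphic to $\DD_{X/S}(n)/m$ and satisfies h-descent. If the fibers of $X\to S$ have dimension at most $d$, then by a) all the $\cZ(U/T)$ lie in degrees $\ge-2d$. It remains to check descent for an \'etale covering of $U$ with \v Cech nerve $U_\bullet$. It suffices to show that $\cZ(U/T)$ is the homotopy limit of $\cZ(U_\bullet/T)$. By the uniform lower bound, this limit commutes with stalks. On stalks the statement follows from a).

c) The map comes from $\Lambda\to\DD_{T/T}/m$ and b). Both sides satisfy h-descent in $T$, so we can compare stalks. The scheme $U_V$ is a disjoint union of quasi-compact open subsets of $\Spec V$, indexed by $U(K)$. Each is the spectrum of a test ring, hence is strictly henselian. So both stalks are $\Lambda^{U(K)}$.
\proofend

\begin{theorem}\label{main}
Let $f:X\to Y$ be a map of schemes over $S$, and $n\le0$. For every torsion sheaf $\F$ on $X_\et$, push-forward of cycles induces a quasi-isomorphism
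$$R\Hom_{X/S}(\F,\DD_{X/S}(n))\cong R\Hom_{Y/S}(Rf_!\F,\DD_{Y/S}(n)).$$
For $Y=S$ and $n=0$ it takes the form
$$R\Hom_{X/S}(\F,\DD_{X/S})\cong R\Hom_S(Rf_!\F,\Z).$$
\end{theorem}

\proof
We first work with $\Lambda$-modules. By Proposition \ref{descent}b), for each $T$ over $S$ there is a complex $\omega^T_X$ on $X_\et$ with
$$R\Gamma(U_\et,\omega^T_X)=R\Gamma(T_h,\cZ(U/S)).$$
The complex $\omega^S_X$ is the derived direct image of $\DD_{X/S}(n)/m$ on $X_\et$. We show that there is an isomorphism, natural in $T$,
\begin{equation}\label{omega}
\omega^T_X\cong Rf^!\omega^T_Y.
\end{equation}
This is clear for an open embedding. For proper $f$, push-forward of cycles gives a trace $Rf_*\omega^T_X\to\omega^T_Y$. These traces are transitive and commute with restriction to open subsets. Hence a compactification defines the map \eqref{omega} in general, independently of the choice, and we can assume that $f$ is proper.

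It suffices to show that for constructible $\F$, the map
\begin{equation}\label{pair}
R\Hom_X(\F,\omega^T_X)\to R\Hom_Y(Rf_*\F,\omega^T_Y)
\end{equation}
is a quasi-isomorphism. As functors of $T$, both sides satisfy h-descent and are uniformly bounded below. So we can pass to the colimit over the neighborhoods of a test ring $V$. The colimit commutes with both $R\Hom$'s, because $\F$ and $Rf_*\F$ are bounded and constructible. By Proposition \ref{descent}a),
$$\colim_T\omega^T_X\cong Rg_*\DD_{X_K}(n)/m$$
for the projection $g:X_K\to X$. The same holds for $Y$, compatibly with push-forward of cycles. By adjunction and proper base change, the stalk of \eqref{pair} is
$$R\Hom_{X_K}(\F_K,\DD_{X_K}(n)/m)\to R\Hom_{Y_K}(Rf_{K*}\F_K,\DD_{Y_K}(n)/m).$$
This is a quasi-isomorphism by Theorem \ref{known}c), which proves \eqref{omega}.

For a torsion sheaf $\F$ and a complex $A$ of torsion free sheaves, we have $R\Hom(\F,A)\cong R\Hom(\F,A\otimes\Q/\Z)[-1]$. If $m\F=0$, this is $R\Hom_\Lambda(\F,A/m)[-1]$. Proposition \ref{descent} and the construction of the trace apply equally to $\Q/\Z$-coefficients, and so define the map of the theorem for all torsion sheaves. It is a quasi-isomorphism if $m\F=0$, by \eqref{omega} for $T=S$. In general $\F$ is the union of its $m$-torsion subsheaves, and both sides turn this union into a homotopy limit. The last statement follows from Proposition \ref{descent}c).
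\proofend

\rem
If $k$ is a perfect field, then the h-cohomology of $\Spec k$ is the Galois cohomology of the stalk at $\bar k$. So for $S=\Spec k$ we have $\omega^S_X\cong\DD_X(n)/m$, and Theorem \ref{main} is \eqref{old}. For other bases, the \'etale topology alone is not enough. If $f$ comes from a purely inseparable field extension of degree $p$, then $Rf_!$ is an equivalence, but push-forward of zero-cycles is multiplication by $p$. The theorem fails for every $n>0$, already over an algebraically closed field, because $\DD(n)$ is zero on a point and $\Z[2n]$ on $\mathbb P^n$.

\section{Biduality}

From now on $n=0$, and all sheaves and $R\Hom$'s are $\Lambda$-linear. Put
$$\omega=\DD_{X/S}/m,\qquad\du(A)=R\HOM_{X/S}(A,\omega).$$
Up to a shift, $\du$ is the $\Z$-linear dual with values in $\DD_{X/S}$. Hence \eqref{bi} is the following statement.

\begin{theorem}\label{bidual}
For every scheme $X$ over $S$, every $m\ge1$ and every constructible sheaf $\F$ of $\Z/m$-modules on $X_\et$, the map $\F\to\du(\du(\F))$ is a quasi-isomorphism on $X/S$.
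\end{theorem}

For a complex $M$ of presheaves on $T_h$, let $M^\vee=R\HOM_{T_h}(M,\Lambda)$ be the dual of its sheafification. Let $\Lambda(U)$ denote the free sheaf on an object $U$. For a complex $A$ of presheaves on $X/S$ and $\alpha=(T,U)$, let $A|_\alpha$ be the complex of presheaves $T'\mapsto A(T',U_{T'})$ on $T_h$. Here $\omega$ and $\du(\F)$ are viewed as presheaves by taking derived sections.

Let $q:U\to T$ be the structure map. Applying \eqref{omega} to $q$, and using Proposition \ref{descent}c), we get
\begin{equation}\label{section}
\du(\F)|_\alpha\cong(Rq_!\F)^\vee,\qquad\text{in particular}\qquad\cZ(U/T)\cong(Rq_!\Lambda)^\vee.
\end{equation}
The second formula holds for any scheme $U$ over $T$. The next lemma is an analog of the reflexivity of constructible sheaves in \cite[VII.4]{FS}.

\begin{lemma}\label{reflexive}
Let $\G$ be a bounded constructible complex on $T_\et$. The stalk of $\G^\vee$ at $V$ is $\Hom(\G_K,\Lambda)$, and $\G\cong\G^{\vee\vee}$.
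\end{lemma}

\proof
The stalk is $R\Hom_{\Spec V}(\G,\Lambda)$. The proof of Proposition \ref{descent}c) shows that $\Lambda\cong Rj_*\Lambda$ for $j:\Spec K\to\Spec V$. As $\Lambda$ is self-injective, the first statement follows.

For the second we can assume that $\G$ is a sheaf. Then so is $\G^\vee$, and the cone $C(\G)$ of $\G\to\G^{\vee\vee}$ lies in degrees $\ge-1$. If $\pi:T'\to T$ is finite, then $\pi_*\Lambda=\Lambda(T')^\vee$. The map $\Lambda(T')\to\Lambda(T')^{\vee\vee}$ is an isomorphism on stalks, because $T'(V)=T'(K)$. Hence $C(\pi_*\Lambda)=0$. Every constructible sheaf $\G$ embeds into such a $\pi_*\Lambda$ (SGA 4 IX 2.14), with constructible cokernel $\G'$, and $C(\G)\cong C(\G')[-1]$. Iterating, we get $C(\G)=0$.
\proofend

\begin{lemma}\label{zero}
Let $\cZ_0(U/T)$ be the term of degree zero of $\cZ(U/T)$. Then $\cZ(U/T)^\vee\to\cZ_0(U/T)^\vee$ is a quasi-isomorphism.
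\end{lemma}

\proof
The triangle of Proposition \ref{descent}a) is a short exact sequence in degree zero, as one sees on stalks. By compactifying, we can therefore assume that $q:U\to T$ is proper. Then $\cZ_0(U/T)\cong\Lambda(U)$, because $U(V)=U(K)$. By proper base change, $\Lambda(U)^\vee\cong Rq_*\Lambda$.

Under \eqref{section}, a zero-cycle $\zeta$ goes to the composition of $\zeta:Rq_*\Lambda\to Rq_*\omega$ with the trace. If $\zeta=x_*(1)$ for a section $x$ of a base change of $q$, this is the restriction $x^*$, because traces are transitive and $qx=\id$. Taking the universal section, we see that $\cZ_0(U/T)\to\cZ(U/T)$ is the canonical map $\Lambda(U)\to\Lambda(U)^{\vee\vee}$. Its dual is a left inverse of $Rq_*\Lambda\to(Rq_*\Lambda)^{\vee\vee}$, hence a quasi-isomorphism by Lemma \ref{reflexive}.
\proofend

Call a complex $A$ of presheaves on $X/S$ {\it negligible} if $(A|_\alpha)^\vee=0$ for all $\alpha$.

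\begin{lemma}\label{negl}
If $A$ is negligible, then $\du(A)=0$.
\end{lemma}

\proof
The restriction of $A$ to $U/T$ is negligible, so it suffices to show that $R\Hom(A,\omega)=0$. We compute this in the derived category of presheaves. For $\alpha=(T,U)$, the functor $A\mapsto A|_\alpha$ has the exact left adjoint
$$(\alpha_!M)(T',U')=\bigoplus_{(T',U')\to\alpha}M(T').$$
Suppose that $M^\vee=0$. By \eqref{section},
\begin{equation}\label{orth}
R\Hom(\alpha_!M,\omega)\cong R\Hom_{T_h}(M,(Rq_!\Lambda)^\vee)\cong R\Hom_{T_h}(Rq_!\Lambda,M^\vee)=0.
\end{equation}
Moreover, $\alpha_!M$ is negligible. Indeed, for $\beta=(T_1,U_1)$, let $\mathcal P$ be the category of schemes $T'$ over $T_1$ equipped with a map $(T',U_1\times_{T_1}T')\to\alpha$. Then $(\alpha_!M)|_\beta$ is the left Kan extension of the presheaf $T'\mapsto M(T')$ on $\mathcal P$. The slice of $\mathcal P$ over $T'$ is the category of all schemes over $T'$. Hence
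$$R\Hom_{(T_1)_h}((\alpha_!M)|_\beta,\Lambda)\cong R\lim_{T'\in\mathcal P}R\Hom_{T'_h}(M,\Lambda)=0.$$
As this holds for all $\beta$, the complex $\alpha_!M$ is negligible.

Now put $A_0=A$, and let $A_{k+1}$ be the cone of $\bigoplus_\alpha\alpha_!(A_k|_\alpha)\to A_k$. By induction all $A_k$ are negligible, and by \eqref{orth} we have $R\Hom(A_{k+1},\omega)\cong R\Hom(A_k,\omega)$. The map $\alpha_!(A_k|_\alpha)\to A_k$ is split surjective on sections over $\alpha$. So $A_k\to A_{k+1}$ is zero on cohomology presheaves, and the homotopy colimit of the $A_k$ vanishes. We conclude that $R\Hom(A,\omega)\cong R\lim_kR\Hom(A_k,\omega)=0$.
\proofend

\noindent{\it Proof of Theorem \ref{bidual}. }
Extending $\F$ by zero to a compactification, we can assume that $X$ is proper, with fibers of dimension at most $d$. By \eqref{section} and Lemma \ref{reflexive}, both $\du(\F)$ and $\omega$ lie in degrees $[-2d,0]$. So $\du(\du(\F))$ lies in degrees $\ge-2d$ for all constructible sheaves $\F$. The dimension shifting of Lemma \ref{reflexive} now reduces us to $\F=\pi_*\Lambda$, with $\pi:X'\to X$ finite. For an object $(T,U)$, write $U'=U\times_XX'$.

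Let $P$ be the complex of presheaves $(T,U)\mapsto z_0(U'/T,*)/m$, and let $L\subset P$ be its term of degree zero. There is a pairing
$$\F\otimes P\to\omega,\qquad\phi\otimes\zeta\mapsto\pi_*(\phi\zeta).$$
By \eqref{omega} for $\pi$, it identifies the sheafification of $P$ with $\du(\F)$. The quotient $P/L$ is negligible by Lemma \ref{zero}, so $\du(P)\cong\du(L)$ by Lemma \ref{negl}. It remains to show that the pairing induces a quasi-isomorphism $\F\to\du(L)$.

Let $\Gamma_\pi\subset X\times_SX'$ be the graph of $\pi$, and consider the objects
$$\beta=(X',X\times_SX'),\qquad\beta^\circ=(X',(X\times_SX')-\Gamma_\pi).$$
The diagonal of $X'$ is a section $\delta\in L(\beta)$ which vanishes on $\beta^\circ$. We claim that it identifies $\Lambda(\beta)/\Lambda(\beta^\circ)$ with the sheafification of $L$. \'Etale coverings over a test ring $V$ spread out to neighborhoods. By Lemma \ref{compact}, it therefore suffices to check this after taking the colimit over the neighborhoods of $V$ and sheafifying on $(X_V)_\et$. There the quotient becomes $\bigoplus_{x\in X'(V)}(\pi x)_*\Lambda$. Since $X'(V)=X'(K)$, its sections over $U$ form the free $\Lambda$-module on $U'(K)$. By Proposition \ref{stalk}a), these are the sections of $L$.

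The product of $(T,U)$ and $\beta$ is $(T_1,U_1)$, with $T_1=T\times_SX'$ and $U_1=U\times_SX'$. The inverse image of $\Gamma_\pi$ in $U_1$ is $U'$, which is \'etale over $T_1$. By the claim, $R\Gamma((T,U),\du(L))$ is the fiber of
$$R\Gamma((T_1,U_1),\omega)\to R\Gamma((T_1,U_1-U'),\omega).$$
By Proposition \ref{descent}, this fiber is
$$R\Gamma((T_1)_h,\cZ(U'/T_1))\cong R\Gamma(U'_\et,\Lambda)\cong R\Gamma((T,U),\F).$$
These identifications are natural in $(T,U)$, so $\du(L)$ is the sheaf $\F$. The map $\F\to\du(L)$ sends a locally constant function $\phi$ on $U'$ to $\pi_*(\phi\delta)$. This is the cycle $U'\subset U_1$ with multiplicity $\phi$, so the map is the identity.
\proofend

\section{Applications}

Geisser's formula for $Rf^!$ allows twists by locally constant sheaves on the target, but not by general constructible ones \cite[Cor.~4.7]{G}. Families of cycles handle all of them.

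\begin{corollary}\label{shriek}
Let $f:X\to S$ be a scheme over $S$, and $\G$ a bounded constructible complex of $\Z/m$-modules on $S$. For $U$ \'etale over $X$,
$$R\Gamma(U_\et,Rf^!\G)\cong R\Hom_{S_h}(\G^\vee,\cZ(U/S)).$$
Moreover, $Rf_!\Z/m\cong\cZ(X/S)^\vee$.
\end{corollary}

\proof
Let $q:U\to S$ be the structure map. By Lemma \ref{reflexive}, the left hand side is
$$R\Hom_{S_h}(Rq_!\Lambda,\G^{\vee\vee})\cong R\Hom_{S_h}(\G^\vee,(Rq_!\Lambda)^\vee).$$
Now use \eqref{section}. The second statement is the dual of \eqref{section}.
\proofend

The second statement is a relative form of Suslin's duality between higher Chow groups and cohomology with compact support \cite{Su}. Biduality also recovers cohomology without support, which can be infinite in characteristic $p$.

\begin{corollary}
For constructible sheaves $\F,\G$ of $\Z/m$-modules on $X$,
$$R\Hom_X(\G,\F)\cong R\Hom_{X/S}(\du(\F),\du(\G)).$$
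In particular, $R\Gamma(X_\et,\Z/m)\cong R\Hom_{X/S}(\DD_{X/S}/m,\DD_{X/S}/m)$.
\end{corollary}

\proof
The right hand side is $R\Hom_{X/S}(\G,\du(\du(\F)))$. Apply Theorem \ref{bidual} and h-descent for \'etale cohomology.
\proofend

Over a test ring, for example the ring of integers of $\mathbb C_p$, no h-localization is needed. We obtain a description of nearby cycles, including $p$-adic ones, with no condition on the reduction.

\begin{corollary}
Let $f:X\to\Spec V$ be a scheme over a test ring, and $j:X_K\to X$ the inclusion. The complex of sheaves on $X_\et$ associated to $U\mapsto z_0(U/V,*)/m$ is quasi-isomorphic to $Rf^!\Z/m$ and to $Rj_*\DD_{X_K}/m$. If $X_K$ is smooth of pure dimension $d$ and $m$ is invertible in $K$, it is quasi-isomorphic to $Rj_*\mu_m^{\otimes d}[2d]$.
\end{corollary}

\proof
Global sections on $(\Spec V)_h$ are the stalk at $V$, so the complex is $\omega^S_X$ for $S=\Spec V$. Apply \eqref{omega}, Proposition \ref{descent}, and the identification $\DD_{X_K}/m\cong\mu_m^{\otimes d}[2d]$ of \cite[Prop.~2.2]{G}.
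\proofend

\end{document}
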